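\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Hexagonal crystallization of droplets in the diffuse interface Ohta--Kawasaki model in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground state of the two-dimensional Ohta--Kawasaki energy with diffuse interfaces in the regime where droplets first appear. Below the known asymptotic threshold the uniform state is the only minimizer. Above it, for every sufficiently small interface width, the least energy per unit area over all flat tori is attained by exactly one function, up to rigid motions. This function is periodic with respect to a triangular lattice and has one droplet per cell. On any large torus, the excess energy of a minimizer controls the defects and the strain of its droplet arrangement, uniformly in the number of droplets. The proof uses the recent theorem on universal optimality of the triangular lattice for point particles.
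\end{abstract}

\section{Introduction}

A mixture whose components attract their own kind tends to separate into two bulk phases. If the phases carry opposite charges, bulk separation is too expensive, and a pattern with an intrinsic length forms instead. Block copolymer melts and reacting mixtures are examples \cite{OK,M02}. When one phase is scarce, the pattern expected in two dimensions is a hexagonal array of droplets.

The standard model is the Ohta--Kawasaki energy \cite{OK}. On a flat torus $\Omega$ it reads
\begin{equation}\label{OK}
\mathcal E[u]=\int_\Omega\Big(\frac{\ep^2}2|\nabla u|^2+W(u)\Big)dx+\frac12\|u-\bar u\|_{-1}^2,
\qquad \|f\|_{-1}^2=\int_\Omega f\,(-\Delta)^{-1}f\,dx.
\end{equation}
Here $W$ is a double-well potential with wells at $\pm1$, and $u\in H^1(\Omega)$ is admissible if its mean is $\bar u$. For small $\ep$, droplets appear when
\begin{equation}\label{regime}
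\bar u=-1+\ep^{2/3}|\ln\ep|^{1/3}\bar\delta,\qquad \bar\delta>0\ \text{fixed}.
\end{equation}

Muratov \cite{M10} analyzed this regime on the unit square torus through a screened sharp interface energy. He found a threshold $\bar\delta_c$ above which its minimizers consist of nearly round, nearly equal droplets with asymptotically uniform density, and he obtained the leading term of $\min\mathcal E$. He conjectured a nearly hexagonal arrangement, and left open the structure of the minimizers of \eqref{OK} itself. Goldman, Muratov and Serfaty derived the $\Gamma$-limit for the droplet density \cite{GMS1}. They also showed that the next order is governed by the renormalized energy of Sandier and Serfaty \cite{GMS2,SS}. Their description of the arrangement concerns the sharp interface energy and holds in an averaged sense. For a bounded number of droplets see \cite{CP,RW}, and for the comparison among lattices of disks see \cite{CO}.

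The problem for point particles has since advanced considerably. A computer-assisted preprint of OpenAI \cite{OA} proves the universal optimality of the triangular lattice conjectured by Cohn and Kumar \cite{CK}. By \cite{PS}, this identifies the minimum of the renormalized energy. Muratov and Simon \cite{MS} have announced uniqueness and defect estimates for equal logarithmic point charges. The result closest to ours is due to Muratov \cite{M26}. Building on announced results for point charges, he proves exact crystallization for a planar sharp interface liquid drop model with kernel $1/|x|$. There the number of droplets is fixed or grows at an unspecified slow rate.

In this paper we prove exact crystallization for the original energy \eqref{OK} in the regime \eqref{regime}. The interfaces are diffuse, the number of droplets is not prescribed, and the smallness required of $\ep$ does not depend on the torus. In particular, the result covers arbitrarily large systems at fixed $\ep$.

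Section \ref{s:main} explains the mechanism and states the theorems. Section \ref{s:diff} describes minimizers on the scale of one droplet. Section \ref{s:conn} compares their energy with that of point charges, and Section \ref{s:proofs} completes the proofs. The appendices contain a stability inequality for point charges, a test configuration, and a second variation estimate.

Functions and point sets on a torus are identified with their periodic lifts. For a periodic set $X$, the sum $\sum_x$ runs over one period, while $\sum_{x\in X}$ and $\sum_{y\ne x}$ run over the whole set. The constants $C,c>0$ and the symbols $O(\cdot)$, $o(1)$, $\ep\ll1$ are uniform in the torus, the minimizer and the droplet. We often prove such uniformity by considering arbitrary sequences and passing to subsequences. Constants in $O_\ep(\cdot)$ may depend on $\ep$.

\section{Heuristics and main results}\label{s:main}

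We assume that $W\in C^\infty(\R)$ is even, vanishes at $\pm1$ and is positive elsewhere, that $W'$ grows at most polynomially, and that
\[
W''\ge W''(1)=:\kappa^{-2}>0\ \text{ on }[1,\infty),\qquad \int_{-1}^1\sqrt{2W}=1.
\]
An example is $W(u)=\frac9{32}(1-u^2)^2$. The \emph{width} of a torus is the length of its shortest nonzero period, and $\Omega$ is \emph{large} if its width is at least $1$. We put
\[
L=|\ln\ep|,\quad \Lambda=\mathbb Z+e^{i\pi/3}\mathbb Z,\quad R_*=\sqrt[3]3,\quad h_*=\tfrac12\sqrt[3]9,\quad \bar\delta_c=\kappa^2h_*,\quad S_*=\frac{2\pi R_*^2}{\bar\delta-\bar\delta_c}.
\]

In suitable units, a droplet of radius $(\ep/L)^{1/3}R$ in an ambient chemical potential $h$ has energy $2\pi R+\frac\pi3R^4-2\pi hR^2$. As $h$ increases, this first vanishes at $h=h_*$ and $R=R_*$. Charge neutrality then requires $L/S_*$ droplets per unit area. Our first theorem confirms this picture, obtained in \cite{M10} for sharp interfaces, for the minimizers of \eqref{OK}. It also gives the optimal order of separation.

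\begin{theorem}\label{t:drop}
Let $\bar u$ be given by \eqref{regime}, let $\ep\ll1$, and let $u$ minimize $\mathcal E$.
\begin{itemize}
\item[(i)] If $\bar\delta<\bar\delta_c$, then $u\equiv\bar u$, whatever the torus.
\item[(ii)] If $\bar\delta>\bar\delta_c$ and $\Omega$ is large, then $\{u>0\}$ has $N=(1+o(1))L|\Omega|/S_*$ components. They have centers $x_i$ with $|x_i-x_j|\ge cL^{-1/2}$ for $i\neq j$. After magnification by $(L/\ep)^{1/3}$, the boundary of each component is $o(1)$-close in $C^1$ to the circle of radius $R_*$ about its center.
\end{itemize}
\end{theorem}

The droplets repel each other through a screened Coulomb kernel, which is a positive mixture of Gaussians. The remaining theorems use the following special case of \cite[Theorem 1.1]{OA}, which we quote without proof.

\medskip\noindent{\bf Universal optimality \cite{OA}.} {\it If $X\subset\R^2$ is periodic, with $N$ points in a period cell of area $\frac{\sqrt3}2N$, then}
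\begin{equation}\label{UO}
\sum_x\sum_{y\ne x}e^{-t|x-y|^2}\ge N\sum_{\lambda\in\Lambda\setminus\{0\}}e^{-t|\lambda|^2}\qquad\text{\it for all }t>0.
\end{equation}

Droplets differ from equal point charges: they exchange mass, deform, have diffuse boundaries and are screened nonlinearly. These effects are small, but a small error per droplet would still allow a small concentration of defects. We will instead bound all errors by a quantity that vanishes on the perfect crystal. This gives our main result.

\begin{theorem}\label{t:main}
Let $\bar u$ be given by \eqref{regime} with $\bar\delta>\bar\delta_c$. There is $\ep_0>0$, depending only on $W$ and $\bar\delta$, such that for $\ep\le\ep_0$ there are numbers $a_\ep,E_\ep>0$ and a function $U_\ep\in C^\infty(\R^2)$ with the following properties.
\begin{itemize}
\item[(i)] $U_\ep$ is $a_\ep\Lambda$-periodic, has mean $\bar u$, and is invariant under the twelve orthogonal symmetries of $\Lambda$. It has one droplet per cell, shaped as in Theorem \ref{t:drop}.
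\item[(ii)] For every flat torus $\Omega$ and every admissible $u$,
\[
\mathcal E[u]\ge E_\ep|\Omega|.
\]
Equality holds if and only if $u(x)=U_\ep(Qx+x_0)$ for a rotation $Q$ and some $x_0\in\R^2$.
\item[(iii)] As $\ep\to0$, we have $\frac{\sqrt3}2La_\ep^2\to S_*$ and $\ep^{-4/3}L^{-2/3}E_\ep\to h_*(\bar\delta-\frac12\bar\delta_c)$.
\end{itemize}
\end{theorem}

Most tori, including the square of \cite{M10}, do not accommodate $U_\ep$. To describe minimizers there, let $X$ be as in \eqref{UO}, and put
\begin{equation}\label{D}
\begin{gathered}
s_x=\min_{Q\in SO(2)}d_H\big((X-x)\cap B_{3/2},\,Q\Lambda\cap B_{3/2}\big),\\
D(X)=\sum_xs_x^2+\big|\{\dist(\cdot,X)\ge\tfrac23\}\big|.
\end{gathered}
\end{equation}
Here $d_H$ is the Hausdorff distance and the area is taken in one period. Thus $D$ counts defects, squared strains and voids.

\begin{theorem}\label{t:def}
In Theorem \ref{t:drop}(ii), the centers can be chosen so that their set $X$, dilated to the density of $\Lambda$, satisfies
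\[
\mathcal E[u]-E_\ep|\Omega|\ge c\,\ep^{4/3}L^{-4/3}D(X).
\]
If $\Omega=\R^2/\mathbb Z^2$, then $D(X)\le C\sqrt N\ln N$.
\end{theorem}

Hence on the unit square, to any fixed accuracy, all but $O(\sqrt N\ln N)$ droplets are surrounded by a regular hexagon of neighbors.

\section{Analysis of the diffuse interface problem}\label{s:diff}

We proceed in four steps, none of which uses \eqref{UO}.
\begin{enumerate}
\item Bound the minimizer and its chemical potential.
\item Identify the droplets and separate them.
\item Determine their radius and their density.
\item Describe the transition layer of each droplet.
\end{enumerate}

\subsection{Scaling}

Put $\eta=\ep^{2/3}L^{1/3}$ and $\ell_0=\eta^{-1/2}$, and measure lengths in units of $(\ep/L)^{1/3}$. Then $\Omega$ becomes a torus $T$, $\bar u=-1+\eta\bar\delta$, and $\mathcal E=\ep^{4/3}L^{-1/3}F$, where
\[
F[u]=A(u)+\frac1{2L}\|u-\bar u\|_{-1}^2,\qquad A(u)=\int_Te(u),\qquad e(u)=\frac\eta2|\nabla u|^2+\frac{W(u)}\eta.
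\]
Large tori now have width at least $L^{1/2}\ell_0$. In this section $u$ is a minimizer on a torus of width at least $c\ell_0$. We set $\ell=\frac1{100}\min\{\text{width},L^{1/2}\ell_0\}$, so that both $\ln\ell$ and $\ln\ell_0$ equal $L/3+O(\ln L)$.

Minimizers exist, are smooth, and solve
\begin{equation}\label{EL}
-\eta\Delta u+\eta^{-1}W'(u)=h,\qquad L\Delta h=u-\bar u.
\end{equation}
For $\omega$ of zero mean, minimality reads
\begin{equation}\label{min}
A(u)\le A(u+\omega)-\int h\omega+\frac1{2L}\|\omega\|_{-1}^2.
\end{equation}
If $\omega$ has zero mean and is supported in a disk of radius $10\ell$, comparison with the Neumann problem in the doubled disk gives
\begin{equation}\label{log}
\|\omega\|_{-1}^2\le\frac1{2\pi}\iint\ln\frac\ell{|y-y'|}\,\omega(y)\omega(y')\,dy\,dy'+C\|\omega\|_{L^1}^2.
\end{equation}
We write $q$ for the odd solution of $q''=W'(q)$ with $q(\pm\infty)=\mp1$. Note that $\int q'^2=1$.

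\subsection{Properties of minimizers}

\begin{lemma}\label{l:sup}
We have $|u|+\eta|h|+\eta|\nabla u|\le C$. With $M=\max|h|$, we also have $|\nabla h|\le C(M/L)^{1/2}$.
\end{lemma}

\begin{proof}
Put $f(t)=W'(t)-2\kappa^2\ep^2t$, $g(t)=f(t)-(t-\bar u)/(2\kappa^2)$ and $z=\eta h-2\kappa^2\ep^2u$. In the original variables,
\[
\ep^2\Delta u=f(u)-z,\qquad \Delta z=2\kappa^2(z-g(u)).
\]
Let $K=\max u$. Since $g'\ge c$ for $|t|\ge1$, the maximum principle gives $f(K)\le\max z\le\max\{g(K),C\}$. If $K>1$, then $g(K)<f(K)$, so $f(K)\le C$. Thus $u$ and $z$ are bounded above, and in the same way below. The gradient bounds follow from \eqref{EL} and interior estimates.
\end{proof}

\begin{lemma}\label{l:am}
Fix $K>0$. Let $\omega\in H^1$ be supported in a disk of radius $K$, with $|\omega|\le K$ and $m=\int\omega$. Then
\begin{equation}\label{am}
A(u)\le A(u+\omega)-\int h\omega+\frac{m^2}{12\pi}+\Big(C\frac{\ell_0^2}{\ell^2}|m|+o(1)\Big)\|\omega\|_{L^1}.
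\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a standard mollifier of radius $\ell$, concentric with the disk. Taylor's formula and \eqref{EL} give
\[
A(u+\omega-m\phi)=A(u+\omega)-m\int h\phi+O\big(\eta^{-1}\ell^{-2}|m|\,\|\omega\|_{L^1}\big).
\]
By \eqref{log}, $\|\omega-m\phi\|_{-1}^2\le\frac{m^2}{2\pi}\ln\ell+C\|\omega\|_{L^1}$. Now apply \eqref{min} to $\omega-m\phi$.
\end{proof}

We will use repeatedly that, by \eqref{EL},
\begin{equation}\label{ext}
u\le\bar u\ \text{ at a maximum of }h,\qquad u\ge\bar u\ \text{ at a minimum of }h.
\end{equation}

\begin{lemma}\label{l:blow}
We have $\eta M\to0$. For any points $y_\ep$, a subsequence of $u(y_\ep+\eta\,\cdot)$ converges in $C^1_{loc}$ to $\pm1$ or to a front $q(n\cdot y-s)$ with $|n|=1$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:sup} we may assume that $u(y_\ep+\eta\,\cdot)\to v$ and that $\eta h(y_\ep+\eta\,\cdot)$ tends to a constant $\lambda$. By \eqref{am}, $v$ minimizes $\int\frac12|\nabla v|^2+W(v)-\lambda v$ under compactly supported perturbations.

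If $\lambda\ne0$, then $W(t)-\lambda t$ has a unique global minimum $t_\lambda$. It is nondegenerate, and $t_\lambda\operatorname{sgn}\lambda>1$. Let $I(\rho)=\int_{B_\rho}|\nabla v|^2+(v-t_\lambda)^2$. Cutting $v$ off to $t_\lambda$ gives $I(\rho)\le C(I(\rho+1)-I(\rho))$. As $I(\rho)\le C\rho^2$, this forces $v\equiv t_\lambda$. At maximum points of $|h|$ this contradicts \eqref{ext}. Hence $\eta M\to0$.

So always $\lambda=0$, and $|v|\le1$ because $|u|\le1+\kappa^2\eta M$ by the maximum principle. In the plane, an entire minimizer with values in $[-1,1]$ is $\pm1$ or a front \cite{Savin}.
\end{proof}

\begin{lemma}\label{l:disk}
We have $M\le C$. For any points $y_\ep$, taken as the origin, the following holds along a subsequence. The potential $h$ tends to a constant $h_0$ in $C^1_{loc}$. There is a set $Z$ such that $u\to2\chi_Z-1$ locally uniformly off $\partial Z$, and $e(u)\,dy$ converges weakly to length measure on $\partial Z$. The set $Z$ is empty or is a disk of radius $1/(2h_0)\in[c,C]$.
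\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} If $M\to\infty$, we first magnify by the factor $M$, replacing $\eta$ by $\eta M\to0$ and $h$ by $h/M$. The terms after $\int h\omega$ in \eqref{am} then become $o(1)\|\omega\|_{L^1}$. If $M$ is bounded, we do not rescale. In both cases $h\to h_0$ by Lemma \ref{l:sup}.

Comparison with the constant $-1$, joined to $u$ in a layer of width $\eta$, bounds the energy locally. The Modica--Mortola theorem \cite{Modica} gives $u\to2\chi_Z-1$ in $L^1_{loc}$. Gluing recovery sequences to $u$ in \eqref{am} gives the convergence of $e(u)\,dy$, together with
\begin{equation}\label{lim}
\operatorname{Per}(Z;B)\le\operatorname{Per}(Z';B)-2h_0v+\frac{v^2}{3\pi}+\vartheta|v|\,|Z\triangle Z'|
\end{equation}
for every disk $B$ and $Z\triangle Z'\Subset B$, where $v=|Z'\cap B|-|Z\cap B|$. Here $\vartheta\le C$, and $\vartheta=0$ for large tori. The last two terms are absent if $M\to\infty$. By the regularity of almost minimizers of perimeter \cite{Maggi} and the first variation, $\partial Z$ is a locally finite disjoint union of circles or lines of curvature $2h_0$.

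\emph{Step 2: uniform convergence.} Suppose that $u\to-1$ in $L^1$ near $\overline{B}_{2\rho}$; the other sign is the same. Choose $s\in(\rho,2\rho)$ with $\int_{\partial B_s}(e(u)+|u+1|)\to0$. Then $u\to-1$ uniformly on $\partial B_s$. Put $A_s=\int_{B_s}e(u)=o(1)$. Replace $u$ in $B_s$ by $-1$, interpolating radially in a layer of width $\eta$. By \eqref{am},
\[
A_s\le C\eta+C\int_{B_s}|u+1|\le C\eta+C(\eta A_s)^{1/2}+CA_s^2.
\]
The last term bounds $|\{u>0\}\cap B_s|$, by the coarea formula and the isoperimetric inequality for the levels in $(-\frac12,0)$. Hence $A_s\le C\eta$. A front has infinite energy, so by Lemma \ref{l:blow} we get $u\to-1$ uniformly in $B_{\rho/2}$.

\emph{Step 3: $M$ is bounded.} Otherwise, center at maximum points of $|h|$, so that $h_0=\pm1$. A circle in $\partial Z$ would violate \eqref{lim}, since $2\pi R-2\pi R^2$ is strictly concave. So $\partial Z=\varnothing$, and comparison with a large disk shows that $u\to h_0$. For $h_0=1$ this contradicts \eqref{ext}. For $h_0=-1$, the function $v=(u+1)/\eta$ satisfies $-\eta^2\Delta v+(\kappa^{-2}+o(1))v\le-\frac12$ in $B_1$. The maximum principle gives $u(0)<-1$, again contradicting \eqref{ext}.

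\emph{Step 4: the set $Z$.} We now have $u-\bar u\ge-C\eta$. The mean of $h$ over $\partial B_s(y)$ equals
\begin{equation}\label{mv}
h(y)+\frac1{2\pi L}\int\ln_+\frac s{|y-y'|}\,(u(y')-\bar u)\,dy'.
\end{equation}
For every fixed $\tau>0$ it follows that
\begin{equation}\label{mv2}
\liminf\big(\text{mean of $h$ over }\partial B_{\tau\ell_0}\big)\ge h_0+\frac{|Z|}{3\pi}.
\end{equation}
Thus $|Z|\le C$, and $Z$ is a finite union of disks of radius $1/(2h_0)$. By \eqref{lim} with $v=0$, there is at most one.
\end{proof}

For $\ep\ll1$ we therefore have disks $B_{R_i}(x_i)$, the \emph{droplets}, whose mutual distances tend to infinity. Outside an $o(1)$-neighborhood of their boundaries, $u=1+o(1)$ in the droplets and $u=-1+o(1)$ elsewhere. Fix $t_0\in(\frac12,1)$ with $W''\ge\frac12\kappa^{-2}$ on $[t_0,\infty)$, and let $\Sigma=\{|u|\le t_0\}$. Exponential barriers in \eqref{EL} give
\begin{equation}\label{decay}
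\big||u|-1\big|+\eta|\nabla u|\le C\eta+Ce^{-c\dist(\cdot,\Sigma)/\eta}.
\end{equation}

Let $\varrho(y)$ be the smaller of $\ell_0$ and the distance from $y$ to the droplets. We claim that
\begin{equation}\label{outer}
\big|\nabla^j(u+1-\eta\kappa^2h)\big|\le C_j\eta^2\varrho^{-j}\qquad\text{where }\varrho\ge1,\quad j\ge0.
\end{equation}
Indeed, on $B_{\varrho/2}(y)$ and in units of $\varrho$, the bounded functions $v=(u+1)/\eta$ and $h$ solve
\[
-(\eta/\varrho)^2\Delta v+\eta^{-1}W'(-1+\eta v)=h,\qquad \Delta h=\eta\varrho^2L^{-1}(v-\bar\delta).
\]
The second equation bounds $h$ in $C^{j+1}_{loc}$ once $v$ is bounded in $C^j_{loc}$. The maximum principle for the differentiated first equation transfers this bound to $v$. So all derivatives are bounded, and the first equation gives $v-\kappa^2h=O(\eta)$ in every $C^j_{loc}$.

The next proof adapts Lieb's separation argument for point charges (see \cite{RS}).

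\begin{lemma}\label{l:sep}
Distinct droplets satisfy $|x_i-x_j|\ge c\ell_0$.
\end{lemma}

\begin{proof}
Let $\omega$ be $u+1$ times a cutoff which equals $1$ in $B_{R_i+1}(x_i)$ and vanishes outside $B_{R_i+2}(x_i)$. Put $m=\int\omega\ge c$, $s=c\ell_0\le\ell$, and $\omega_z=\omega(\cdot-z)$ for $s<|z|<2s$. If the support of $\omega_z$ is at distance at least $1$ from all droplets, then \eqref{decay} and $W'^2\le CW$ give $A(u-\omega+\omega_z)\le A(u)+C\eta^{1/2}$. By \eqref{min} and \eqref{log},
\[
\int h(\omega_z-\omega)\le\frac{m^2\ln s+C}{2\pi L}.
\]
By \eqref{mv} with radius $6s$, at most $CL$ droplets meet $B_{3s}(x_i)$. The excluded $z$ thus fill a fraction $O(L\eta)$ of the annulus, and the inequality persists for the average over all $z$. By \eqref{mv} again, that average is at least
\[
\frac m{2\pi L}\Big(m\ln s+c\ln_+\frac s{|x_i-x_j|}-C\Big).
\]
Comparing the two bounds proves the lemma.
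\end{proof}

\subsection{Limiting behavior}

As in \cite{M10}, the radii are found by inserting and removing droplets.

\begin{proposition}\label{p:large}
Let $T$ be large and $\ep\ll1$. If $\bar\delta<\bar\delta_c$, there are no droplets. If $\bar\delta>\bar\delta_c$, then $R_i=R_*+o(1)$ for all $i$, and the number $N$ of droplets satisfies $\eta|T|/N=S_*+o(1)$.
\end{proposition}

\begin{proof}
Adding a disk of radius $R_*$ in \eqref{lim} gives $h_0\le h_*$. Hence $\max h\le h_*+o(1)$. If $Z$ is a disk of radius $R$, removing it gives $R\ge R_*$, while \eqref{mv2} gives $\frac1{2R}+\frac{R^2}3\le h_*$. The left side increases on $[R_*,\infty)$ and equals $h_*$ at $R_*$. So $R=R_*$, and the mean of $h$ over $\partial B_{\tau\ell_0}(x_i)$ tends to $h_*$.

Where $\varrho\ge1$, \eqref{outer} gives
\begin{equation}\label{hout}
L\Delta h=\eta(\kappa^2h-\bar\delta)+O(\eta^2).
\end{equation}
If a droplet exists, then $\max h\to h_*>1/(2R_*)$. The maximum is then attained where \eqref{hout} holds, and so $\bar\delta\ge\bar\delta_c$.

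Let $\bar\delta>\bar\delta_c$. Then $\Delta h<0$ where $\varrho\ge1$, so $N\ge1$. Fix a small $\tau>0$. By Lemma \ref{l:sep}, near the unit circle $h(x_i+\tau\ell_0\,\cdot)$ converges to a harmonic function which is at most $h_*$ and has mean $h_*$ on that circle. This function is the constant $h_*$. By the minimum principle, $h\to h_*$ uniformly outside the disks $B_{\tau\ell_0}(x_i)$, which fill a fraction $O(\tau^2)$ of $T$. Hence the mean $\bar h$ of $h$ tends to $h_*$. By \eqref{outer}, the mass constraint reads
\begin{equation}\label{neut}
\sum_i\big(2\pi R_i^2+o(1)\big)=\eta|T|\big(\bar\delta-\kappa^2\bar h+o(1)\big),
\end{equation}
which gives the density.
\end{proof}

From now on $\bar\delta>\bar\delta_c$. Let $T_a=\R^2/a\Lambda$. We fix a compact interval $\mathcal I=\mathcal I_\ep$ on which $\eta|T_a|=S_*+o(1)$, wide enough that every minimizer on a large torus has $|T|/N=|T_a|$ for some $a\in\mathcal I$.

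\begin{proposition}\label{p:cell}
For $a\in\mathcal I$, a minimizer on $T_a$ has exactly one droplet, of radius $R_*+o(1)$. Its energy is $F_*+o(1)$, where $F_*=S_*h_*(\bar\delta-\frac12\bar\delta_c)$.
\end{proposition}

\begin{proof}
The profile $q((|y|-R_*)/\eta)$, cut off and corrected by a constant to have mean $\bar u$, has energy $F_*+o(1)$.

A minimizer has boundedly many droplets by Lemma \ref{l:sep}. Away from them $h(\ell_0\,\cdot)$ converges to a bounded harmonic function on a punctured torus, hence to a constant $\bar h$. Thus $A(u)\ge\sum2\pi R_i+\frac12\kappa^2S_*\bar h^2-o(1)$. For $C\le\rho\le\ell_0/L$, the flux of $L\nabla h$ through $\partial B_\rho(x_i)$ is $2\pi R_i^2+o(1)$. So the non-local energy $\frac L2\int|\nabla h|^2$ is at least $\sum\frac\pi3R_i^4-o(1)$. Using \eqref{neut},
\[
F[u]\ge F_*+\sum_i\Big(2\pi R_i+\frac\pi3R_i^4-2\pi h_*R_i^2\Big)+\frac{\kappa^2S_*}2(\bar h-h_*)^2-o(1).
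\]
Each summand is nonnegative and, for $R_i\ge c$, vanishes only at $R_*$. Hence $R_i\to R_*$ and $\bar h\to h_*$, and \eqref{neut} gives $N=1$.
\end{proof}

\subsection{Fine structure of the interfaces}

Fix an even $p\in C_c^\infty(\R)$ with $(\int pq')^2\ge\frac34\int p^2>0$, and a radial cutoff $\zeta\in C_c^\infty(B_4;[0,1])$ equal to $1$ on $B_3$. Write
\[
[f]^2=\int_{-1/4}^{1/4}\big(\eta f_z^2+\eta^{-1}f^2\big)\,dz.
\]
The use of stability below follows Tonegawa \cite{Ton}.

\begin{proposition}\label{p:prof}
Let $T$ be large, or let $T=T_a$ with $a\in\mathcal I$. After moving $x_i$ by $o(1)$, the following holds in polar coordinates $(\rho,\theta)$ about $x_i$. There is a function $\gamma(\theta)$ with $\|\gamma-R_*\|_{C^1}=o(1)$ and $\int\gamma e^{i\theta}d\theta=0$, such that $v(z,\theta)=u(\gamma(\theta)+z,\theta)$ satisfies, uniformly in $\theta$,
\begin{equation}\label{prof}
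\int v\,p(z/\eta)\,dz=0,\qquad [v-q(\cdot/\eta)]^2+\eta\int_{-1/4}^{1/4}v_\theta^2\,dz=o(1).
\end{equation}
Moreover, $\int_0^3|u_\rho|\,d\rho\le C$, and $\{u=0\}\cap B_4(x_i)$ is $o(1)$-close in $C^1$ to $\partial B_{R_*}(x_i)$.
\end{proposition}

\begin{proof}
Take $x_i=0$ and $\psi=\zeta|\nabla u|$. Kato's inequality gives $-\eta^2\Delta|\nabla u|+W''(u)|\nabla u|\le\eta|\nabla h|$. Integrating against $\zeta$, and using $|\nabla u|\le Ce(u)$ on $\Sigma$, we get $\int\psi\le C$. Also $\psi\le C/\eta$.

Test the second variation of $F$ with $\psi-\phi\int\psi$, where $\phi$ is the mollifier of Lemma \ref{l:am}. The non-local term is $O(1)$ by \eqref{log}, and the local terms containing $\phi$ are $O(\eta^{-1}\ell^{-2})=O(1)$. Hence $\int\eta|\nabla\psi|^2+\eta^{-1}W''(u)\psi^2\ge-C$. Differentiating \eqref{EL} and testing with $\zeta^2\nabla u$, as in \cite{SZ}, rewrites this as
\[
\eta\int\zeta^2\big(|\nabla^2u|^2-|\nabla|\nabla u||^2\big)\le C+\int\big(\eta|\nabla u|^2|\nabla\zeta|^2+\zeta^2\nabla h\cdot\nabla u\big)\le C.
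\]
The bracket on the left is at least $|\nabla u|^2K^2$, where $K$ is the curvature of the level line. By Lemma \ref{l:blow}, $\eta|\nabla u|\ge c$ where $|u|\le\frac12$. With $\Gamma_t=\{u=t\}\cap B_3$, the coarea formula gives
\[
\int_{-1/2}^{1/2}\int_{\Gamma_t}K^2\,d\mathcal H^1dt\le C,\qquad \int_{-1}^1\sqrt{2W(t)}\,\mathcal H^1(\Gamma_t)\,dt\le2\pi R_*+o(1).
\]
For regular $t$ in a compact subset of $(-1,1)$, some component of $\Gamma_t$ surrounds $B_{R_*-o(1)}$. We can therefore choose $|t|\le\frac12$ with $\int_{\Gamma_t}K^2\le C$ and $\mathcal H^1(\Gamma_t)=2\pi R_*+o(1)$. A closed curve has $\int K^2\ge4\pi^2/\text{length}$, so $\Gamma_t$ is connected. Its arclength parametrization is bounded in $H^2$, and so converges in $C^1$ to that of the circle.

By Lemma \ref{l:blow}, $\Sigma\cap B_4$ lies within $C\eta$ of $\Gamma_t$, and every blow-up on $\Gamma_t$ is a front whose direction $n$ is radial and outward. This gives the assertion about $\{u=0\}$. Since $\int pq=0\ne\int pq'$, the first equation in \eqref{prof} has a locally unique solution $\gamma$ within $o(\eta)$ of the zero level. Its derivative is $\gamma'=-\int u_\theta p/\int u_\rho p=o(1)$. The integral estimates follow from \eqref{decay} and dominated convergence.

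The same construction works, continuously in $x$, for any origin $x$ near $0$. It gives $\int\gamma e^{i\theta}d\theta=-\pi x+O(|x|^2)+o(1)$. By Brouwer's theorem this vanishes for some $x=o(1)$.
\end{proof}

The \emph{centers} of the droplets will always be those given by Proposition \ref{p:prof}.

\section{Connection to the energy of point charges}\label{s:conn}

For every admissible $u$ and every $k\in H^1(T)$,
\begin{equation}\label{dual}
F[u]\ge\mathcal L(u,k):=A(u)-\int k(u-\bar u)-\frac L2\int|\nabla k|^2,
\end{equation}
with equality if $L\Delta k=u-\bar u$. We will choose $k$ by cutting the minimizer on a lattice cell into pieces and attaching one piece to each droplet. Duality with a transplanted potential is also used in \cite{MS,M26}, and our treatment of screening follows \cite[Sec.~4]{M10}.

Let $a\in\mathcal I$. Let $U$ be a minimizer on $T_a$ with center $0$, let $H$ be its potential from \eqref{EL}, and put $\nu=U+1-\eta\kappa^2H$. Let $G$ be the fundamental solution of $-\Delta+\kappa^2\eta/L$ in $\R^2$. Then
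\[
H=\bar\delta\kappa^{-2}-L^{-1}G*\nu,\qquad G(ay)=Y(y):=\frac1{2\pi}K_0(\mu|y|),\qquad \mu=\kappa a\sqrt{\eta/L}\asymp L^{-1/2}.
\]

Fix a smooth radial function $\xi\ge0$ which is positive exactly on $B_{0.7}$. For a discrete set $X$ and $x\in X$, let $\Theta_x^X(y)=\xi(\frac{y-x}a)/\sum_{x'\in X}\xi(\frac{y-x'}a)$ on $B_{0.7a}(x)$, and $\Theta^X_x=0$ elsewhere. Put
\[
m=\int\zeta\nu=2\pi R_*^2+o(1),\qquad \beta=\zeta\nu/m,\qquad \alpha=(\Theta_0^{a\Lambda}-\zeta)\nu.
\]
Then $\nu$ is the sum of the $a\Lambda$-translates of $m\beta+\alpha$. By \eqref{outer}, $|\alpha|\le C\eta^2$ and $\|\alpha\|_{L^1}\le C\eta$.

Now let $X$ be any $ca$-separated set on a torus $T$, with $N$ points per period. To each $x\in X$ assign, periodically, a rotation $Q_x$ and an excess charge $b_x\in[-1,1]$. Let $U_x,H_x,\zeta_x,\beta_x,\alpha_x$ be the compositions of $U,H,\zeta,\beta,\alpha$ with $y\mapsto Q_x^{-1}(y-x)$. We replace $\alpha_x$ by $0$ if another point of $X$ lies within $0.8a$ of $x$. Define
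\begin{gather*}
\sigma_0=\sum_{x\in X}(m\beta_x+\alpha_x),\qquad \sigma=\sigma_0+\sum_{x\in X}b_x\beta_x,\qquad k=\bar\delta\kappa^{-2}-L^{-1}G*\sigma,\\
\tilde k=k+\sum_{x\in X}\zeta_x(H_x-k),\qquad w=-1+\sigma_0+\eta\kappa^2\tilde k.
\end{gather*}
Thus $w=U_x$ on $B_3(x)$. Separation gives $|k|\le C$. Since $L\Delta k=\sigma+\eta\kappa^2k-\eta\bar\delta$ is bounded and has gradient $O(1/\eta)$, potential estimates give
\begin{equation}\label{kb}
|\nabla k|\le CL^{-1/2},\qquad |\nabla^2k|\le C(1+L^{-1}|\ln\eta|)\le C.
\end{equation}

We measure the failure of $(w,k)$ to solve \eqref{EL} by
\[
\mathcal R=-\eta\Delta w+\eta^{-1}W'(w)-k,\qquad j_x=k-H_x+b_xL^{-1}G*\beta_x.
\]
With a constant $C_0$ fixed in the next proof, the reduced energy is
\[
P(X,b)=\mathcal L(w,k)+\sum_xb_x\int(H_x-k)\beta_x-C_0\eta\int_T\mathcal R^2-C_0\sum_x\int_{B_4(x)}|\nabla j_x|^2.
\]
For $T=T_a$, $X=a\Lambda$, $Q_x=\mathrm{id}$ and $b=0$ we have $(w,k)=(U,H)$, which is a critical point of $\mathcal L$. Hence
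\begin{equation}\label{crit}
P(a\Lambda,b)=F[U]+O_\ep(b^2).
\end{equation}

\begin{proposition}\label{p:low}
Let $u$ be a minimizer on a large torus, or on $T_{a'}$ with $a'\in\mathcal I$. Let $X$ be the set of its centers, and let the $Q_x$ be arbitrary. For $\ep\ll1$ there are $b_x=o(1)$ such that
\[
F[u]\ge P(X,b)-\frac1{24\pi}\sum_xb_x^2,
\]
with equality only if $b=0$ and $u=w$.
\end{proposition}

\begin{proof}
Let $g_x(\theta)$ be the function $\gamma$ of Proposition \ref{p:prof} for $u$ at $x$, minus that for $U_x$. It has no first harmonics, and $\|g_x\|_{C^1}=o(1)$. Let $\chi(\rho)$ be a cutoff supported in $|\rho-R_*|<1$ and equal to $1$ for $|\rho-R_*|\le\frac12$. With $\bar g_x$ the mean of $g_x$, set
\begin{equation}\label{bx}
b_x=-\int\chi g_x\,\partial_\rho U_x\,dy=4\pi R_*\bar g_x+o(1)\|g_x\|_{L^2}.
\end{equation}
This determines $k$ and $w$.

The potential of $u$ is $h=\bar\delta\kappa^{-2}-L^{-1}G*(u+1-\eta\kappa^2h)$. The difference between this source and $\sigma$ is bounded, is $o(1)$ in each $L^1(B_4(x))$, and is $O(\eta^2)$ elsewhere. By separation, $k-h=o(1)$ uniformly. Therefore
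\begin{equation}\label{kin}
k=\frac1{2R_*}+o(1)\quad\text{on each }B_4(x).
\end{equation}

Let $\Phi_t$ be the diffeomorphism given by $(\rho,\theta)\mapsto(\rho+t\chi(\rho)g_x(\theta),\theta)$ near each $x$ and by the identity elsewhere. We join $w$ to $u$ by
\begin{equation}\label{path}
u^t=(w+t\psi)\circ\Phi_t^{-1},\qquad \psi=u\circ\Phi_1-w,\qquad 0\le t\le1.
\end{equation}
Put $\varphi(t)=\mathcal L(u^t,k)$. Lemma \ref{l:var} gives
\[
\varphi''(t)\ge\frac c\eta\int\psi^2+\frac1{R_*}\sum_x\int\Big(\frac12g_x'^2-(1+o(1))g_x^2\Big)d\theta.
\]
The last form is coercive on harmonics of order at least two. The mean contributes $-(\pi/R_*+o(1))\bar g_x^2$ to $\int_0^1(1-t)\varphi''dt$. By \eqref{bx} and $R_*^3=3$, we have $b_x^2/(24\pi)=2\pi\bar g_x^2/R_*+o(1)\|g_x\|_{L^2}^2$. Hence
\begin{equation}\label{second}
\int_0^1(1-t)\varphi''dt\ge\frac c\eta\int\psi^2+\sum_x\Big(c\|g_x\|_{L^2}^2-\frac{b_x^2}{24\pi}\Big).
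\end{equation}

Since $\mathcal R=H_x-k$ on $B_3(x)$,
\[
\varphi'(0)=\int\mathcal R\psi-\sum_x\int(H_x-k)\chi g_x\,\partial_\rho U_x\,dy.
\]
Replacing $H_x-k$ by its $\beta_x$-average turns the term of $x$ into $b_x\int(H_x-k)\beta_x$. By the bound $\int_0^3|U_\rho|\,d\rho\le C$, the Sobolev inequality on rays and Poincar\'e's inequality, the error is at most
\[
C\|g_x\|_{L^2}\|\nabla(H_x-k)\|_{L^2(B_4(x))}\le C\|g_x\|_{L^2}\big(\|\nabla j_x\|_{L^2(B_4(x))}+L^{-1}\|g_x\|_{L^2}\big).
\]
For $C_0$ large, Young's inequality bounds these errors and $|\int\mathcal R\psi|$ by half of the positive terms in \eqref{second} plus the two penalty terms in $P$. The claim follows from $F[u]\ge\varphi(1)$ and Taylor's formula. Equality forces $\psi=0$ and $g_x=0$ for all $x$.
\end{proof}

We next show that $P$ is the energy of point charges plus small, smooth and essentially local terms.

\begin{proposition}\label{p:exp}
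There are $c_0,c_1$ and $c_2=\frac1{12\pi}+o(1)$, depending only on $U$, such that
\begin{equation}\label{exp}
\begin{aligned}
P(X,b)={}&\frac1{2L}\sum_x\sum_{y\ne x}(m+b_x)(m+b_y)G(x-y)+\frac{\eta\bar\delta^2}{2\kappa^2}|T|\\
&+\sum_x\Big(c_0+c_1b_x+c_2b_x^2+\sum_{n\ge2}f_x^n\Big)+O\big(\eta^2|\{\dist(\cdot,X)\ge0.7a\}|\big).
\end{aligned}
\end{equation}
Here $|f_x^n|\le\epsilon_n:=C\eta^{1/2}n^Ce^{-cn/\sqrt L}$.

Suppose that $X\cap B_{(n+2)a}(x)$ is $0.9a$-separated and comes within $\frac23a$ of every point of $B_a(x)$. Then $f_x^n$ is a fixed function of the data $(y/a,Q_y,b_y)$ with $|y-x|<(n+1)a$. This function is invariant under rotations and translations, and its first and second derivatives are bounded by $\epsilon_n$.
\end{proposition}

\begin{proof}
Integrating by parts with $L\Delta k=\sigma+\eta\kappa^2k-\eta\bar\delta$, we obtain the identity
\begin{align*}
P={}&\frac1{2L}\int_T\sigma\,G*\sigma-\frac{\bar\delta}{\kappa^2}\int_T\sigma+\frac{\eta\bar\delta^2}{2\kappa^2}|T|+\sum_xb_x\int H\beta\\
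&+\int_Tr-C_0\sum_x\int_{B_4(x)}|\nabla j_x|^2,\\
r={}&e(w)-\frac{\eta\kappa^2}2\tilde k^2+\frac{\eta\kappa^2}2(k-\tilde k)^2-C_0\eta\mathcal R^2.
\end{align*}
For $|y|\ge c$, the function $L^{-1}Y$ and each derivative of $Y$ are $O(e^{-\mu|y|/2})$. We treat the terms in turn.

(a) The self-interaction and the integral of $(m+b_x)\beta_x$ give a quadratic polynomial in $b_x$, with $c_2=\frac1{2L}\int\beta\,G*\beta\to\frac1{12\pi}$. For $y\ne x$,
\[
\int\beta_x\,G*\beta_y-G(x-y)=O\big(a^{-1}e^{-\mu|x-y|/(2a)}\big),\qquad a^{-1}\le C\eta^{1/2}.
\]
The terms containing $\alpha_x$ or $\alpha_y$ obey the same bound with $\eta$ in place of $a^{-1}$.

(b) On $B_3(x)$ we have $r=e(U_x)-\frac12\eta\kappa^2H_x^2+\eta(\frac12\kappa^2-C_0)(k-H_x)^2$. The first two terms contribute to $c_0$, and the last is $O(\eta)$.

(c) Outside the disks $B_3(x)$ we have $\sigma_0=O(\eta^2)$. By Taylor's formula,
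\[
\eta^{-2}\big(\eta^{-1}W(w)-\tfrac12\eta\kappa^2\tilde k^2\big)\qquad\text{and}\qquad\eta^{-1}\big(\eta^{-1}W'(w)-\tilde k\big)
\]
are smooth functions of $(\tilde k,\eta^{-2}\sigma_0)$, with bounds independent of $\eta$. Also $\nabla w$ and $\Delta w$ are $O(\eta)$. Hence $r=O(\eta)$ on $B_4(x)\setminus B_3(x)$, and $r=O(\eta^2)$ outside the disks $B_4(x)$. We distribute the latter part among the points of $X$ with the weights $\Theta_x^X$. This gives $O(\eta)$ per point and leaves the last term of \eqref{exp}.

(d) The field of $\beta_x$ cancels in $j_x$. Summing the remaining fields gives $|\nabla j_x|\le C/a$ on $B_4(x)$, so $\int_{B_4(x)}|\nabla j_x|^2=O(\eta)$.

Let $f_x$ be the sum of the small terms assigned to $x$ in (a)--(d). Define $f_x^{(n)}$ in the same way, with the source at each $y$ multiplied by a smooth cutoff which equals $1$ for $|x-y|\le na$ and $0$ for $|x-y|\ge(n+1)a$. Put $f_x^2=f_x^{(2)}$ and $f_x^n=f_x^{(n)}-f_x^{(n-1)}$ for $n>2$. The decay of $Y$ gives $|f_x^n|\le\epsilon_n$.

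For the derivatives, use invariance to fix $x=0$ and $Q_x=\mathrm{id}$. Then no derivative falls on $U_x$, $H_x$, $\beta_x$ or $\alpha_x$, and all integrals are over fixed subsets of $B_{0.7a}$. On this disk, for $y\neq x$, the functions
\[
\Theta_x^X,\qquad \eta^{-2}\alpha_y,\qquad L^{-1}G*\beta_y,\qquad (\eta L)^{-1}G*\alpha_y
\]
are uniformly smooth in $Q_y$ and in all positions measured in units of $a$. This follows from \eqref{outer} and the hypotheses on $X$. The derivatives of the last two carry the same exponential factor as above. So differentiation preserves each estimate, up to a power of $n$.
\end{proof}

Finally, $P$ also gives an upper bound. For $b=0$, the function $\hat w=-1+\sigma+\eta\kappa^2k$ satisfies $L\Delta k=\hat w-\bar u$. It is therefore admissible, and $F[\hat w]=\mathcal L(\hat w,k)$. Since $\hat w-w=\eta\kappa^2\sum_{x\in X}\zeta_xj_x$, Taylor's formula yields
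\begin{equation}\label{up}
\min F\le P(X,0)+C\eta\int_T\mathcal R^2+C\sum_x\int_{B_4(x)}\big(\eta j_x^2+|\nabla j_x|^2\big).
\end{equation}
By (b)--(d), the last two terms are $O(\eta N+\eta^3|T|)$.

\section{Proof of the theorems}\label{s:proofs}

We use the fact that every torus is finitely covered by a large one, and that lifting a function preserves its energy per unit area.

\paragraph{Proof of Theorem \ref{t:drop}.}
Part (ii) follows from Lemma \ref{l:sep} and Propositions \ref{p:large} and \ref{p:prof}. For part (i) it suffices to consider large tori. There are no droplets by Proposition \ref{p:large}, so $u=-1+o(1)$ uniformly. Since $W$ is strictly convex near $-1$, Jensen's inequality gives $u\equiv\bar u$. \qed

\paragraph{Proof of Theorem \ref{t:main}.}
\emph{Step 1: the cell minimizer is symmetric.} Fix $a\in\mathcal I$ and $U$ as in Section \ref{s:conn}. For $a'$ near $a$, take $T=T_{a'}$ and $Q_x=\mathrm{id}$, and set
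\[
\Pi(S,b)=P(a'\Lambda,b)-\frac{b^2}{24\pi},\qquad S=\eta|T_{a'}|.
\]
For any fixed $C$ we have $\sum_nn^C\epsilon_n\le\eta^{1/3}$ when $\ep\ll1$. By Proposition \ref{p:exp} and \eqref{ewald}, in a fixed neighborhood of $(S_*,0)$ the Hessian of $\Pi$ differs by $o(1)$ from that of
\[
\frac{(m+b)^2}{2\kappa^2S}+\frac{b^2}{24\pi}.
\]
The latter is positive definite, so $\Pi$ is strictly convex there.

By \eqref{crit}, $\Pi(\eta|T_a|,b)\ge F[U]$. Proposition \ref{p:low} with $a'=a$ then shows that every minimizer on $T_a$ with center $0$ equals $U$. In particular, $U$ is invariant under the orthogonal symmetries of $\Lambda$. We write $U=U^a$.

\emph{Step 2: large tori.} Let $u$ be a minimizer on a large torus $T$, with centers $X$. Choose $a\in\mathcal I$ with $|T|=N|T_a|$, and put $D=D(X/a)$. In complex notation, let $Q_x$ be the rotation by
\[
\frac16\arg\sum_{y\in X,\ |y-x|<3a/2}(y-x)^6,
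\]
and let $Q_x$ be arbitrary if the sum vanishes. By Step 1, the ambiguity by multiples of $\pi/3$ does not affect $P$. Near a lattice this angle is a smooth function of the positions and is covariant under rotations. Thus Lemma \ref{l:null} applies to each family $(f_x^n)$, with size $Cn^C\epsilon_n$. We apply Proposition \ref{p:yuk}, with marks $b_x/m$, to the pair sum in \eqref{exp}. The last term of \eqref{exp} is $O(\eta D)$. Altogether,
\[
P(X,b)\ge NP_0+P_1\sum_xb_x+\Big(\frac cL-C\eta^{1/3}\Big)D+\Big(\frac1{12\pi}-o(1)\Big)\sum_xb_x^2.
\]
In both of these results, the constant and linear terms are those of the perfect lattice with equal marks. So $P_0+P_1b$ is the first-order Taylor polynomial of $P(a\Lambda,b)$, and \eqref{crit} gives $P_0=F[U^a]$ and $P_1=0$. By Proposition \ref{p:low},
\begin{equation}\label{key}
F[u]\ge NF[U^a]+\frac cLD+c\sum_xb_x^2.
\end{equation}
If $F[u]=NF[U^a]$, then $D=0$, $b=0$ and $u=w$. By \eqref{rig}, $X$ is then a rigid image of $a\Lambda$, and $w$ is the corresponding image of $U^a$.

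\emph{Step 3: all tori.} By scaling, $a\mapsto F[U^a]/|T_a|$ is continuous. Let $\bar E$ be its minimum over $\mathcal I$. By \eqref{key} and lifting, $F\ge\bar E|T|$ on every torus. A function attaining equality lifts to a minimizer on a large torus. By Step 2 it is a rigid image of some $U^a$ with $a\in\mathcal I$ optimal. Conversely, such images attain equality.

\emph{Step 4: the optimal spacing is unique.} Let $a$ be optimal, define $\Pi$ from $U^a$, and put $\tilde\Pi(S,b)=\Pi(S,b)-\bar ES/\eta$. By \eqref{crit}, $\tilde\Pi$ and $\partial_b\tilde\Pi$ vanish at $(\eta|T_a|,0)$. For $X=a'\Lambda$ and $b=0$, both $\mathcal R$ and $j_x$ are $O_\ep(|a'-a|)$ in the norms appearing in \eqref{up}. So Step 3 and \eqref{up} give $\tilde\Pi(S,0)\ge-O_\ep(|a'-a|^2)$, and $\partial_S\tilde\Pi$ vanishes at that point too. By strict convexity, $\tilde\Pi>0$ elsewhere in the neighborhood.

If $a'\in\mathcal I$ is also optimal, Proposition \ref{p:low} for $u=U^{a'}$ gives $\tilde\Pi(\eta|T_{a'}|,b)\le0$ for some $b=o(1)$. Hence $a'=a$.

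Returning to the original variables, where $E_\ep=\eta\bar E$, we obtain (ii). Parts (i) and (iii) follow from Step 1 and Propositions \ref{p:cell} and \ref{p:prof}. \qed

\paragraph{Proof of Theorem \ref{t:def}.}
The first assertion follows from \eqref{key}. On the unit square we have $N\asymp L$. Let $X'$ be the set from Lemma \ref{l:test}, and use $aX'$ in \eqref{up}, with rotations as in Step 2. Proposition \ref{p:exp} and \eqref{crit} give
\[
\min F\le NF[U^a]+CL^{-1}\sqrt N\ln N+C\eta^{1/3}N.
\]
Comparison with \eqref{key} gives the bound on $D$. \qed

\appendix

\section{Stability inequality}

In this appendix $X$ is as in \eqref{UO} and is $d$-separated, $D=D(X)$, and $b_x\in[-1,1]$ are periodic marks. Constants depend only on $d$.

A \emph{bond} is a pair of points at distance less than $\frac32$. If its endpoints have $s_x,s_y\le s\ll1$, then the lattices fitted at $x$ and $y$ in \eqref{D} differ near $x$ by a rigid motion of size $O(s)$. Call $x$ \emph{$n$-regular} if $s:=\max\{s_y:|y-x|\le20n\}\le cn^{-2}$, with $c$ small and fixed. Following lattice paths from such an $x$, we find a rotation $Q$ and points $x_\lambda\in X$, with $x_0=x$, such that
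\begin{equation}\label{rig}
z_\lambda:=Q^{-1}(x_\lambda-x)-\lambda\quad\text{satisfies}\quad|z_\lambda|\le Cn^2s\le10^{-2},\qquad\lambda\in\Lambda\cap B_{15n}.
\end{equation}
These points are unique by separation. They exhaust $X\cap B_{14n}(x)$, since each has exactly six bonds. Let $\Lambda_n$ be the hexagon of lattice points at most $4n$ steps from $0$.

The next lemma is a many-body version of Theil's resummation of distant interactions into bonds \cite{Theil}.

\begin{lemma}\label{l:null}
Let $f$ be a function of $(y_\lambda,b_\lambda)_{\lambda\in\Lambda_n}$, defined when $|b_\lambda|\le1$ and $(y_\lambda)$ is within $10^{-2}$ of a rotated and translated copy of $\Lambda_n$. Assume that $f$ is invariant under rotations, translations and the relabeling $\lambda\mapsto e^{i\pi/3}\lambda$, and that its partial derivatives of order at most two are bounded by $\epsilon$. Let $(f_x)$ be periodic, with $|f_x|\le\epsilon$ for all $x$ and $f_x=f((x_\lambda,b_{x_\lambda})_\lambda)$ for $n$-regular $x$. Then
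\[
\Big|\sum_x(f_x-f^0-f^1b_x)\Big|\le Cn^C\epsilon\Big(D+\sum_xb_x^2\Big),
\]
where $f^0+f^1b$ is the first-order Taylor polynomial of $b\mapsto f((\lambda,b)_\lambda)$.
\end{lemma}

\begin{proof}
At most $Cn^6D$ points per period are not $n$-regular. We may thus discard all terms within distance $Cn$ of such points. At a regular point, Taylor's formula gives
\[
f_x=f^0+l(z)+\sum_\lambda d_\lambda b_{x_\lambda}+O\Big(n^C\epsilon\Big(s^2+\sum_\lambda b_{x_\lambda}^2\Big)\Big),\qquad\sum_\lambda d_\lambda=f^1,
\]
where the linear form $l$ vanishes on infinitesimal rigid motions. The errors sum to an admissible quantity.

Proceeding triangle by triangle, one sees that $z$ is determined, up to such a motion, by the linearized elongations of the bonds $e$ of $\Lambda_n$, with constant $Cn^2$. So $l$ is a combination of these elongations with coefficients $|c_e|\le Cn^C\epsilon$. By averaging, we may take $c_e$ invariant under rotation by $\pi/3$. Up to an admissible error, we may replace each linearized elongation by the true bond length minus one.

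Now sum over $x$. By \eqref{rig}, each remaining mark receives the total coefficient $f^1$. Each remaining bond of $X$ receives the sum of the $c_e$ over the bonds of $\Lambda_n$ in one direction, which is $\frac13\sum_ec_e$. It therefore suffices to show that
\[
\sum_{x\text{ 1-regular}}\ \sum_{0<|y-x|<3/2}(|x-y|-1)=O(D).
\]
The Voronoi cell of a $1$-regular point has area $\frac{\sqrt3}2+\frac1{2\sqrt3}\sum_y(|x-y|-1)+O(s_x^2)$. The other cells number $O(D)$ and, by \eqref{D}, have total area $O(D)$. All the areas add up to $\frac{\sqrt3}2N$, and the claim follows.
\end{proof}

We next make \eqref{UO} quantitative for steep Gaussians. The covering argument is the classical one for circle packings \cite{FT}.

\begin{lemma}\label{l:gauss}
Let $\varphi_t(r)=e^{-t(r^2-1)}$. For all sufficiently large $t$,
\[
\sum_x\sum_{y\ne x}\varphi_t(|x-y|)\ge N\sum_{\lambda\in\Lambda\setminus\{0\}}\varphi_t(|\lambda|)+cD.
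\]
\end{lemma}

\begin{proof}
Let $\varphi$ be $\varphi_t$ cut off smoothly between $r=1.3$ and $r=1.4$. Split $\varphi_t-\varphi$ smoothly into annuli and apply Lemma \ref{l:null}. Its pair sum then differs from the lattice value by $o(1)D$ as $t\to\infty$. It remains to show that $\sum_x\sum_{y\ne x}\varphi(|x-y|)\ge6N+cD$, with $c$ independent of $t$.

Let $\omega(r)$ be the overlap area of two disks of radius $1/\sqrt3$ with centers at distance $r$, divided by its value $\omega_1=\frac13(\frac\pi3-\frac{\sqrt3}2)$ at $r=1$. Put $\omega_x=\sum_{y\ne x}\omega(|x-y|)$. If $\mathsf n$ is the multiplicity with which the disks centered on $X$ cover the torus, then
\begin{equation}\label{cover}
\omega_1\sum_x(\omega_x-6)=\int(\mathsf n-1)(\mathsf n-2)\ge2|\{\mathsf n=0\}|.
\end{equation}

Suppose first that the points of $X\cap B_2(x)$ are at least $1$ apart. Then no three of their open disks meet. So the other disks cut disjoint arcs from the circle about $x$, with half-angles $\alpha_y\le\pi/6$ and $\sum\alpha_y\le\pi$. The overlap is proportional to the strictly convex function $\alpha_y-\sin\alpha_y\cos\alpha_y$, so $\omega(|x-y|)\le6\alpha_y/\pi$. Thus $\omega_x\le6$. Equality requires six neighbors at distance $1$, and then $s_x=0$.

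By compactness, for each small $\tau>0$ there is $\tau'>0$ such that every $x$ satisfies one of the following:
\begin{itemize}
\item[(a)] $B_2(x)$ contains two points at distance at most $1-\tau'$;
\item[(b)] (a) fails and $\omega_x\le6-\tau'$;
\item[(c)] (a) and (b) fail, and $s_x\le\tau$.
\end{itemize}
Put
\[
\Delta_x=\sum_{y\ne x}\varphi(|x-y|)-6-\frac{2t}{|\omega'(1)|}(\omega_x-6).
\]
Always $\Delta_x\ge-Ct$, while $\Delta_x\ge e^{t\tau'}-Ct$ at an endpoint of a pair as in (a). Each such endpoint lies in boundedly many disks $B_2(x)$. So for large $t$, the sum of $\Delta_x$ over the points of type (a) is at least their number. For type (b), $\Delta_x\ge1$. For type (c), with $v_y=|x-y|^2-1$ for the six neighbors,
\[
\Delta_x\ge\sum_y\big(e^{-tv_y}-1+tv_y-Ctv_y^2\big)\ge\sum_yv_y^2
\]
if $\tau$ is small and $t$ is large, because $e^{-v}-1+v\ge c\min\{v^2,|v|\}$.

If $x$ and its six neighbors are of type (c), then $s_x^2$ is controlled by the squared elongations of their twelve bonds. The number of the other points is controlled by the number of points of types (a) and (b). Hence $\sum_x\Delta_x\ge c\sum_xs_x^2$, and \eqref{cover} finishes the proof.
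\end{proof}

For a radial kernel $K$, set
\[
\mathcal J(K)=\sum_x\sum_{y\ne x}(1+b_x)(1+b_y)K(x-y)-\sum_x(1+2b_x)\sum_{\lambda\in\Lambda\setminus\{0\}}K(\lambda).
\]

\begin{proposition}\label{p:yuk}
Let $0<\mu\le\frac12$ and $Y=\frac1{2\pi}K_0(\mu|\cdot|)$. Then $\mathcal J(Y)\ge cD-C|\ln\mu|\sum_xb_x^2$.
\end{proposition}

\begin{proof}
We have $Y=\int_0^\infty e^{-\mu^2s}p_s\,ds$, where $p_s$ is the heat kernel. Let $Y_1$ be the integral over $s\le s_0$, with $s_0\ge1$ to be chosen. The Fourier transform of $Y-Y_1$ is $e^{-s_0(\mu^2+|k|^2)}/(\mu^2+|k|^2)$. Split it smoothly into nonnegative radial parts $\hat Y_2$ and $\hat Y_3$, supported in $|k|\le2$ and $|k|\ge1$ respectively.

For $b=0$, \eqref{UO} and Lemma \ref{l:gauss} give $\mathcal J(Y_1)\ge4c'D$, with $c'>0$ independent of $s_0$ and $\mu$. Put $V_x=\sum_{y\ne x}Y_1(x-y)-\sum_{\lambda\ne0}Y_1(\lambda)$. The marks add
\[
2\sum_xb_xV_x+\sum_x\sum_{y\ne x}b_xb_yY_1(x-y).
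\]
Lemma \ref{l:null}, applied to the differences of successive smooth truncations of $V_x^2$, gives $\sum V_x^2\le C(s_0)D$. Hence $\mathcal J(Y_1)\ge3c'D-C(s_0)\sum b_x^2$.

Since $\hat Y_2\ge0$, Poisson summation gives
\[
\sum_x\sum_{y\in X}(1+b_x)(1+b_y)Y_2(x-y)\ge\frac{2\hat Y_2(0)}{\sqrt3N}\Big(\sum_x(1+b_x)\Big)^2\ge\frac{2\hat Y_2(0)}{\sqrt3}\sum_x(1+2b_x).
\]
The nonzero vectors of the reciprocal lattice of $\Lambda$ have length at least $4\pi/\sqrt3>2$, so $\sum_{\lambda\in\Lambda}Y_2(\lambda)=2\hat Y_2(0)/\sqrt3$. Thus $\mathcal J(Y_2)\ge-Y_2(0)\sum b_x^2$, and $Y_2(0)\le C|\ln\mu|$.

Finally, $Y_3\to0$ in the Schwartz space as $s_0\to\infty$, uniformly in $\mu$. By Lemma \ref{l:null}, we can fix $s_0$ so that $|\mathcal J(Y_3)|\le c'(D+\sum b_x^2)$. Adding the three bounds proves the proposition.
\end{proof}

\section{Upper bound}

For lattices $\Lambda'$ near $\Lambda$, with cell area $|\Lambda'|$, we have
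\begin{equation}\label{ewald}
\sum_{\lambda\in\Lambda'\setminus\{0\}}Y(\lambda)=\frac1{\mu^2|\Lambda'|}+\frac{\ln\mu}{2\pi}+r_\mu(\Lambda'),
\end{equation}
where $r_\mu$ is bounded in $C^2$ uniformly for $\mu\le\frac12$. To see this, split the heat kernel integral at $s=1$ and use Poisson summation for $s>1$.

\begin{lemma}\label{l:test}
Let $N$ be large and $\mu\asymp N^{-1/2}$. On the square torus of area $\frac{\sqrt3}2N$ there is a $c$-separated set $X'$ of $N$ points for which, with $b=0$, we have $\mathcal J(Y)\le C\sqrt N\ln N$.
\end{lemma}

\begin{proof}
Let $l$ be the side of the square, $n_1=\lfloor l\rfloor$ and $n_2=\lfloor l/\sqrt3\rfloor$. The lattice generated by $(l/n_1,0)$ and $(l/(2n_1),l/(2n_2))$ fits the torus and is $O(N^{-1/2})$-close to $\Lambda$. It has $N'=2n_1n_2$ points, with $0\le N-N'\le C\sqrt N$.

Add the missing points one at a time. When $n$ points are present, place the next at a minimum $z$ of their potential $V=\sum_yY(\cdot-y)$. Then $V(z)$ is at most the mean $n/(\mu l)^2$. The maximum principle in $B_1(z)$ gives, for each existing point $y$,
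\[
V(z)\ge V(z)/I_0(\mu)+c\ln_+(1/|y-z|).
\]
Since $(1-1/I_0(\mu))V(z)\le C$, the set remains separated.

The pair sum increases by at most $2n/(\mu l)^2+C$, where $C$ accounts for the periodic images of $z$. Hence the pair sum minus $n^2/(\mu l)^2$ grows by at most $C$ in each step. The conclusion follows from \eqref{ewald}, applied to the initial lattice and to $\Lambda$.
\end{proof}

\section{Second variation}

The following estimate is related to the spectral bounds for diffuse interfaces in \cite{dMS}. Working in coordinates that move with the interface lets the two interfaces be much farther apart than $\eta$.

\begin{lemma}\label{l:var}
Along the path \eqref{path}, uniformly for $0\le t\le1$,
\[
\frac{d^2}{dt^2}\mathcal L(u^t,k)\ge\frac c\eta\int\psi^2+\frac1{R_*}\sum_x\int\Big(\frac12g_x'^2-(1+o(1))g_x^2\Big)d\theta.
\]
\end{lemma}

\begin{proof}
\emph{The layers.} Fix a droplet and drop the index $x$. Let $\gamma^0$ be the curve of $U_x$. For $|z|\le\frac14$, put $\gamma=\gamma^0+tg$, $\rho=\gamma+z$ and $v(z,\theta)=u^t(\rho,\theta)$. Then $v$ is affine in $t$, with $\dot v=\psi$ expressed in the variables $(z,\theta)$. So \eqref{prof} holds for every $t$, and both $\psi$ and $\psi_\theta$ are orthogonal to $p(z/\eta)$. With $B=v_\theta-\gamma'v_z$ we have $\eta\int B^2dz=o(1)$. The energy of the layer is
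\[
\iint\Big\{\Big(\frac\eta2v_z^2+\frac{W(v)}\eta\Big)\rho+\frac{\eta B^2}{2\rho}\Big\}\,dz\,d\theta.
\]
Since $\dot B=\psi_\theta-g'v_z-\gamma'\psi_z$ and $\ddot B=-2g'\psi_z$, the second derivative of the integrand is
\[
\Big(\eta\psi_z^2+\frac{W''(v)}\eta\psi^2\Big)\rho+2g\Big(\eta v_z\psi_z+\frac{W'(v)}\eta\psi\Big)+\frac\eta\rho\Big(\dot B-\frac{Bg}\rho\Big)^2-\frac{2\eta}\rho Bg'\psi_z.
\]
We integrate the four terms in $z$ at fixed $\theta$.

The first gives at least $c[\psi]^2$. Otherwise, normalize $[\psi]=1$, rescale by $\eta$ and take a weak limit $\psi_\infty\in H^1(\R)$. The integrand is nonnegative outside a fixed interval, so $\int\psi_\infty'^2+W''(q)\psi_\infty^2\le0$. This form is nonnegative with kernel $\R q'$, and $\int p\psi_\infty=0\ne\int pq'$. Hence $\psi_\infty=0$. The negative part of the integrand then disappears in the limit, and the integral is at least $c-o(1)$, a contradiction.

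The second term gives $o(1)|g|[\psi]$, by \eqref{prof} and $q''=W'(q)$. The fourth gives $o(1)|g'|[\psi]$. For the third, note that
\[
\int\Big(\dot B-\frac{Bg}\rho\Big)p(z/\eta)\,dz=-g'\int pq'+o(1)\big(|g|+|g'|+[\psi]\big).
\]
By the Cauchy--Schwarz inequality and the choice of $p$, it gives at least $\frac3{4R_*}g'^2-o(1)(g^2+g'^2+[\psi]^2)$.

\emph{Outside the layers.} Here $v=w+t\psi$ is within $C\eta$ of a well and $|\nabla v|\le C$, by \eqref{decay}. Pull $A$ back by $\Phi_t$. The coefficients are close to the Euclidean ones, and their $t$-derivatives of order $j=1,2$ are $O((|g|+|g'|)^j)$ and vanish outside the disks $B_3(x)$. Since $W''(v)\ge c$, Young's inequality bounds the second derivative from below by $c\eta^{-1}\int\psi^2-C\eta\sum_x\|g_x\|_{H^1}^2$, the integral being taken over this region.

\emph{The field term.} Write $-\int ku^t=-\int(w+t\psi)K_t$, where $K_t=(k\circ\Phi_t)\det\nabla\Phi_t$. By \eqref{kb}, $|\dot K_t|\le C|g|$ and $|\ddot K_t|\le Cg^2$. Near one droplet,
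\[
\Big|\int\psi\dot K_t\Big|\le C\eta^{1/2}\Big(\|g\|_{L^2}^2+\eta^{-1}\int_{B_3}\psi^2\Big).
\]
In $\int(w+t\psi)\ddot K_t$ we may replace $w+t\psi$ by $2\chi_{B_{R_*}}-1$, with error $o(1)\|g\|_{L^2}^2$. By \eqref{kb} and \eqref{kin}, what remains is
\[
-2\frac{d^2}{dt^2}\int_0^{2\pi}\!\!\int_0^{R_*+tg}k\rho\,d\rho\,d\theta=-\Big(\frac1{R_*}+o(1)\Big)\int g^2d\theta.
\]
Adding the three contributions proves the lemma.
\end{proof}

\end{document}
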